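\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\makeatletter
\let\c@equation\c@subsection
\makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HZ}{H\ZZ}
\newcommand{\HZt}{H\tilde{\ZZ}}
\newcommand{\Spc}{\mathsf{Spc}}
\newcommand{\SH}{\mathsf{SH}}
\newcommand{\DM}{\mathsf{DM}}
\newcommand{\coAlg}{\mathsf{coAlg}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\Ss}{\mathsf{S}}
\newcommand{\Om}{\Omega^\infty_s}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
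\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\eff}{\mathrm{eff}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tfib}{tfib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\title[Motivic homotopy types as coalgebras]{Motivic homotopy types as coalgebras: iterated $\PP^1$-suspensions and Voevodsky motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a higher Freudenthal theorem for motivic spaces over a field of characteristic zero and use it to classify the simply connected motivic homotopy types of weight at least two. They are equivalent to coalgebras over the $r$-fold $\PP^1$-suspension-loop comonad, for every $1\leq r\leq\infty$. This gives recognition principles for iterated $\PP^1$-suspensions and for motivic suspension spectra. If the field has finite $2$-cohomological dimension, they are also equivalent to coalgebras in Voevodsky's category of motives with integer coefficients. Rationally, over a field that is not formally real, they are equivalent to Lie algebras in motives; this is a motivic form of Quillen's theorem.
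\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is a field of characteristic zero, and categories, limits and coalgebras are meant in the $\infty$-categorical sense. We write $\Spc_*$ for pointed motivic spaces over $k$ and $T$ for $\PP^1$. An object is \emph{$c$-connective} if its homotopy sheaves vanish below degree $c$.

\subsection{The motivic Freudenthal and Hurewicz maps}

A pointed motivic space $X$ comes with maps
\begin{align}
\label{eq:units}
  X\longrightarrow\Omega^r_T\Sigma^r_TX\longrightarrow\Omega^\infty\Sigma^\infty X\longrightarrow\Omega^\infty(\HZ\wedge\Sigma^\infty X).
\end{align}
The targets depend only on successively simpler invariants of $X$: its $r$-fold $\PP^1$-suspension, its suspension spectrum, and its reduced motive $\tilde M(X)=\HZ\wedge\Sigma^\infty X$. Here we identify $\HZ$-modules with Voevodsky's category $\DM(k)$ \cite{RO}. We ask what structure on these invariants determines $X$, and which objects with that structure come from a space.

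\subsection{Iterating these maps}

Each map out of $X$ in \eqref{eq:units} is the unit of an adjunction $F\dashv G$, and $FX$ is a coalgebra over the comonad $\K=FG$. Any $\K$-coalgebra $Y$ has a cosimplicial cobar construction
\begin{align*}
  \fC(Y)\colon\qquad GY\rightrightarrows G\K Y\ \cdots,\qquad \fC(Y)^n=G\K^nY,
\end{align*}
and $\fC(FX)$ is the resolution of $X$ obtained by iterating the unit. For ordinary simply connected spaces, Blomquist and Harper proved that $\Tot\fC$ inverts iterated suspension \cite{BH}, as Lawson had conjectured, and that it inverts integral chains \cite{BH2}.

For motivic spaces simple connectivity is not enough (Remark \ref{rem:sharp}); a condition on weights is also needed. Call $X$ \emph{$q$-effective} if its $S^1$-suspension spectrum lies in the localizing subcategory generated by the $\Gm^{\wedge q}\wedge U_+$, with $U$ smooth. Let $\cS_r\subset\Spc_*$ consist of the spaces that are $(2+r)$-connective and $(2+r)$-effective, and put $\cS=\cS_0$.

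The category $\cS$ contains the class $O(S^{4,2})$ to which the $\PP^1$-Freudenthal theorem of Asok, Bachmann and Hopkins \cite{ABH} applies. Examples are all double $\PP^1$-suspensions, Thom spaces of rank at least two, $\A^n\smallsetminus0$ for $n\geq3$, and $BSL_n$.

For a motivic ring spectrum $R$, let $\cD_R$ be the category of $R$-modules whose underlying spectrum is $2$-connective and $2$-effective, and put $\cD=\cD_\one$. Thus $\cD_{\HZ}$ consists of the motives $N(2)[4]$ with $N$ effective and connective.

\subsection{The main result}

\begin{thm}
\label{MainTheorem}
Let $F$ be one of the following functors.
\begin{itemize}
\item[(a)] The iterated suspension $\Sigma^r_T\colon\cS\to\cS_r$, for $r\geq1$.
\item[(b)] The functor $R\wedge\Sigma^\infty\colon\cS\to\cD_R$, where the fiber of $\one\to R$ is effective and $1$-connective. Examples are $R=\one$ and the Milnor--Witt motivic cohomology spectrum $R=\HZt$.
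\item[(c)] The integral motive $\tilde M\colon\cS\to\cD_{\HZ}$, provided that $\cd_2(k)<\infty$.
\end{itemize}
Then the right adjoint $G$, which is $\Omega^r_T$ or $\Omega^\infty$, takes values in $\cS$, and $F$ induces an equivalence
\begin{align*}
  \cS\ \simeq\ \coAlg_\K
\end{align*}
with the category of all coalgebras over $\K=FG$ in the target of $F$. Explicitly, with totalizations formed in $\Spc_*$:
\begin{itemize}
\item[(i)] for every $\K$-coalgebra $Y$, the space $\Tot\fC(Y)$ lies in $\cS$ and the counit $F\Tot\fC(Y)\to Y$ is an equivalence;
\item[(ii)] for every $X\in\cS$, the unit $X\to\Tot\fC(FX)$ is an equivalence.
\end{itemize}
\end{thm}

Case (c) applies to algebraically closed fields, $p$-adic fields, totally imaginary number fields, and their finitely generated extensions. With rational coefficients there is a model that involves no comonad. Let $\cS_\QQ\subset\cS$ consist of the spaces whose homotopy sheaves are $\QQ$-vector spaces.

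\begin{thm}
\label{thm:Lie}
Suppose that $k$ is not formally real. Then $\cS_\QQ$ is equivalent to the category of Lie algebras $L$ in $\DM^\eff(k,\QQ)$ whose underlying motive is $1$-connective and $2$-effective. If $X$ corresponds to $L$, then $\pi_{i+1}X$ is the $i$-th homology sheaf of $L$, and $\tilde M(X)$ is the reduced Chevalley--Eilenberg complex of $L$.
\end{thm}

\subsection{Classification and characterization theorems}

The next three statements follow at once from Theorem \ref{MainTheorem}, for each of the functors $F$ listed there.

\begin{thm}[Classification]
Two spaces in $\cS$ are equivalent exactly when their images under $F$ are equivalent as $\K$-coalgebras.
\end{thm}

\begin{thm}[Classification of maps]
For any pointed motivic space $A$ and any $X\in\cS$, we have $\Map(A,X)\simeq\Tot\Map(FA,\K^\bullet FX)$.
\end{thm}

For example, if $\cd_2(k)<\infty$ and $U$ is smooth and affine, then by \cite{AHW} the $SL_n$-torsors on $U$ are classified by coalgebra maps of motives $M(U)\to\tilde M(BSL_n)$.

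\begin{thm}[Characterization]
An object in the target of $F$ is equivalent to $FX$ for some $X\in\cS$ exactly when it admits a $\K$-coalgebra structure.
\end{thm}

\begin{rem}
\label{rem:sharp}
Some hypothesis on $k$ is needed in (c). If $k$ is formally real, the self-map $\langle-1\rangle-1\in GW(k)$ of $T^{\wedge2}$ is not nilpotent, but it induces zero on motives. Its telescope is a nontrivial object of $\cS$ with zero motive.

Some hypothesis on weights is needed as well. Suppose that $k$ has extensions $L$ and $L'$ of degrees $3$ and $2$, and put $U=\Spec(L\times L')$. Let $X$ take the value $*$ on the connected smooth schemes that map to $U$, and the value $S^2$ on the others. This presheaf is birational and $\A^1$-invariant. It is therefore a nontrivial simply connected motivic space, and $X\wedge U_+\simeq*$. The unit of $GW(k)$ is a difference of transfers from $L$ and $L'$, so $\one$ is a retract of $\Sigma^\infty U_+$. Hence $\Sigma^\infty X=0$.

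We do not treat weight one or positive characteristic.
\end{rem}

\subsection{Strategy and related work}

Two parts of the picture were known. The first is conservativity, proved for motives of spectra in \cite{Ba18}, for $\Gm$-stabilization in \cite{BY,Ba21}, and for motives of spaces in \cite{ABH}. The second is completion, as in statement (ii). Theorems of this kind were proved by Bachmann \cite{Ba21} for $S^1$-spectra and by Bachmann, Engelmann and Mattis \cite{BEM} for motivic spaces. The new assertion in Theorem \ref{MainTheorem} is (i): every coalgebra is realized by a space.

The closest precedent that we know for Theorem \ref{thm:Lie} is the rational description of spheres and of $SL_n$ by Asok, Fasel and Hopkins \cite{AFH}. Other approaches to rational motivic homotopy types are due to Guzman \cite{Gu} and Iwanari \cite{Iw}.

We follow the plan of \cite{BH,BH2}, which builds on Dundas' higher Hurewicz theorem \cite{Du} and on Ching--Harper \cite{CH}: one proves uniform estimates for the cubes formed by iterating the unit. The estimate for a single step comes from \cite{ABH}.

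For Voevodsky motives that plan meets an obstacle. The Hurewicz map kills the Hopf map $\eta$, so iterating it need not increase connectivity at all. We therefore prove a form of Goodwillie's higher Blakers--Massey theorem \cite{Go} in which connectivity is replaced by an arbitrary multiplicative filtration. We apply it to a filtration that counts $S^1$ and $\Gm$ equally at the prime $2$. The idea that such a filtration converges when the cohomological dimension is finite comes from Levine's work on the slice tower \cite{Le13}; see also \cite{BEO}.

\subsection{Organization of the paper}

Section \ref{sec:outline} states the estimates and deduces Theorem \ref{MainTheorem} from them. Sections \ref{sec:analysis} and \ref{sec:small} prove the estimates, and Section \ref{sec:rational} proves Theorem \ref{thm:Lie}. The results that we quote, labelled (B1)--(B6), are stated in Section \ref{sec:background}.

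\section{Outline of the argument}
\label{sec:outline}

We factor $\Sigma^\infty\dashv\Omega^\infty$ through motivic $S^1$-spectra:
\begin{align*}
  \Ss\colon\Spc_*\rightleftarrows\SH^{S^1}(k)\colon\Om,\qquad\qquad
  \sigma\colon\SH^{S^1}(k)\rightleftarrows\SH(k)\colon\omega.
\end{align*}
A \emph{cell of type $(c,q)$} is $S^c\wedge\Gm^{\wedge q}\wedge U_+$ with $U$ smooth, or one of its suspension spectra. ``Built from'' refers to colimits and extensions.

\begin{defn}
A \emph{gauge} is a sequence $\cJ_0\supset\cJ_1\supset\cdots$ of classes of $S^1$-spectra, each closed under colimits and extensions, such that $\cJ_0$ is the class of connective spectra and
\begin{align*}
  \Sigma\cJ_n\subset\cJ_{n+1},\qquad \cJ_m\wedge\cJ_n\subset\cJ_{m+n}.
\end{align*}
It is \emph{adapted to $R$} if, for every $2$-effective $E\in\cJ_n$, the fiber of $E\to\omega(R\wedge\sigma E)$ lies in $\cJ_{n+1}$.
\end{defn}

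\begin{defn}
An $S^1$-spectrum or $\PP^1$-spectrum $N$ is \emph{$n$-small} if it is built from cells of types $(c,q)$ with $c,q\geq0$ and $c+q\geq n$, and if $N[1/2]$ is $n$-connective.
\end{defn}

The $n$-connective $S^1$-spectra form a gauge, and so do the $n$-small ones. By (B2), both $\sigma$ and $\omega$ preserve $n$-smallness. So does smashing with an effective connective spectrum.

\begin{prop}
\label{prop:adapted}
The connectivity gauge is adapted to every $R$ as in Theorem \ref{MainTheorem}(b). The smallness gauge is adapted to $\HZ$ if $k$ is not formally real.
\end{prop}

\begin{prop}
\label{prop:adjoints}
The functor $\Sigma^\infty$ is conservative on $\cS$. Moreover $\Omega^\infty\cD\subset\cS$ and $\Omega^r_T\cS_r\subset\cS$.
\end{prop}

In the next two theorems $R$ is effective and connective, $\cJ$ is a gauge adapted to $R$, and $F=R\wedge\Sigma^\infty$. Call a cube in $\cS$ \emph{uniform} if, for every $m\geq0$, the total fiber $P$ of each $m$-dimensional face is simply connected and satisfies $\Ss P\in\Sigma^2\cJ_m$.

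\begin{thm}[Higher Freudenthal and Hurewicz theorem]
\label{thm:higher}
If $\cX$ is a uniform $d$-cube, then $\cX\to GF\cX$ is a uniform $(d+1)$-cube.
\end{thm}

\begin{thm}
\label{thm:tower}
Let $Y\in\cD_R$ be a $\K$-coalgebra and put $P_n=\Tot_n\fC(Y)$. Then $P_n\in\cS$, and:
\begin{itemize}
\item[(a)] the fiber $\Phi_n$ of $P_n\to P_{n-1}$ is simply connected, and both $\Ss\Phi_n$ and the fiber of $\Ss P_n\to\Ss P_{n-1}$ lie in $\Sigma^2\cJ_n$;
\item[(b)] the fiber of $\Ss P_n\to\Tot_n\Ss\fC(Y)$ lies in $\Sigma^4\cJ_{n+1}$.
\end{itemize}
\end{thm}

For the smallness gauge, the following result allows us to pass to the limit. Write $\K_\infty=\Sigma^\infty\Omega^\infty$.

\begin{thm}
\label{thm:limits}
Suppose that $\cd_2(k)<\infty$.
\begin{itemize}
\item[(a)] A tower in $\SH(k)$ whose $n$-th term is $n$-small has limit zero.
\item[(b)] Let $\{E_n\}$ be a tower in $\cD$ such that $E_n\to E_{n-1}$ has $n$-small fiber, and let $E$ be its limit in $\SH(k)$. Then $E\in\cD$, and $E\to E_n$ has $(n+1)$-small fiber.
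\item[(c)] If a map in $\cD$ has $n$-small fiber, so does its image under $\K_\infty$.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
We first check that $F$ is conservative. In case (a) this follows from Proposition \ref{prop:adjoints}. In the other cases put $I=\fib(\one\to R)$. If $C\in\cD$ and $R\wedge C=0$, then $C\simeq I^{\wedge n}\wedge C$ for all $n$. So $C$ is $n$-connective for all $n$ in case (b), and $n$-small for all $n$ in case (c), by (B6). In both cases $C=0$, and Proposition \ref{prop:adjoints} applies.

It is now enough to prove (i). Indeed, (i) provides a fully faithful right adjoint to the conservative functor $\cS\to\coAlg_\K$, which is then an equivalence; see \cite[4.7.3]{HA}. Recall that $F\fC(Y)$ is split, with limit $Y$.

\emph{Case (b).} Use the connectivity gauge and put $X=\Tot\fC(Y)=\lim P_n$. By Theorem \ref{thm:tower}(a) and (B1), $\Phi_n$ is $(n+2)$-connective. Hence $X\to P_n$ and $\Ss X\to\Ss P_n$ have $(n+3)$-connective fibers. So $X$ is simply connected. Also $\Ss X/f_2\Ss X$ is $n$-connective for all $n$, because $P_n$ is $2$-effective. Thus $X\in\cS$. By Theorem \ref{thm:tower}(b), the composite
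\begin{align}
\label{eq:comparison}
  FX\longrightarrow FP_n\longrightarrow\Tot_nF\fC(Y)
\end{align}
has $(n+3)$-connective fiber. Taking the limit over $n$ gives $FX\simeq Y$.

\emph{Case (c).} Use the smallness gauge; $k$ is not formally real because $\cd_2(k)$ is finite. Theorem \ref{thm:limits}(b) applies to $E_n=\Sigma^\infty P_n$, by Theorem \ref{thm:tower}(a). Let $E$ be the limit. By Theorem \ref{thm:limits}(a) and (c),
\begin{align}
\label{eq:good}
  \K_\infty^jE\simeq\lim_n\K^j_\infty E_n\qquad\text{for all }j\geq0.
\end{align}
The cones over towers in $\cD$ that satisfy \eqref{eq:good} form a full subcategory preserved by $\K_\infty$. Forgetting the vertex embeds this subcategory fully faithfully in the category of towers, compatibly with $\K_\infty$. Therefore the $\K_\infty$-coalgebra structure of the tower $\{\Sigma^\infty P_n\}$ extends to the cone $E\to\{E_n\}$.

By case (b) with $R=\one$, this cone is obtained by applying $\Sigma^\infty$ to a cone $X\to\{P_n\}$ in $\cS$. Moreover
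\begin{align*}
  X\simeq\Tot\Omega^\infty\K^\bullet_\infty E\simeq\lim_n\Tot\Omega^\infty\K^\bullet_\infty E_n\simeq\lim_nP_n=\Tot\fC(Y).
\end{align*}
Both maps in \eqref{eq:comparison} have $(n+1)$-small fibers, by Theorems \ref{thm:limits}(b) and \ref{thm:tower}(b). So $FX\simeq Y$ by Theorem \ref{thm:limits}(a).

\emph{Case (a).} Since $\Sigma^r_T\fC(Y)$ is split and $T$ is stably invertible, $\Sigma^\infty\fC(Y)$ is split in $\cD$. By case (b) and the Barr--Beck theorem, $\fC(Y)$ has a limit $X$ in $\cS$ that is preserved by $\Sigma^\infty$. Split limits are preserved by all functors. So (ii) for $\Sigma^\infty$, applied to $X$ and to each $\fC(Y)^n$, shows that $X$ is also the limit in $\Spc_*$. The map $\Sigma^r_TX\to Y$ lies in $\cS$ and becomes an equivalence under $\Sigma^\infty$. Hence it is an equivalence.
\end{proof}

\section{Homotopical analysis}
\label{sec:analysis}

This section proves Propositions \ref{prop:adapted} and \ref{prop:adjoints} and Theorems \ref{thm:higher} and \ref{thm:tower}.

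\subsection{Fibers before and after stabilization}

Let $\Phi\to X\to B$ be a fiber sequence of pointed motivic spaces, or of cubes of such, with $B$ objectwise connected. In Nisnevich sheaves, $X$ is the bar construction $|\Phi\times(\Omega B)^\bullet|$, and $B$ is $|(\Omega B)^\bullet|$. The skeletal filtration therefore gives $\fib(\Ss X\to\Ss B)$ an exhaustive increasing filtration with quotients
\begin{align}
\label{eq:bar}
  \Ss\Phi\wedge(\Sigma\Ss\Omega B)^{\wedge j},\qquad j\geq0.
\end{align}

Call a class of $S^1$-spectra \emph{admissible} if it is closed under colimits, extensions and smashing with connective spectra, and contains all $m$-connective spectra for some $m$. Every shift of a term of a gauge is admissible.

\begin{prop}
\label{prop:fibers}
Let $\cE$ be an admissible class, or the class of $q$-effective spectra.
\begin{itemize}
\item[(a)] If $f\colon X\to B$ has fiber $\Phi$ and $B$ is simply connected, then $\Ss\Phi\in\cE$ if and only if $\fib(\Ss f)\in\cE$.
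\item[(b)] If $E\in\cE$ is $1$-connective, then $\Ss\Om E\in\cE$.
\end{itemize}
\end{prop}

\begin{proof}
A spectrum $E$ is $q$-effective if and only if $E/f_qE$ is $m$-connective for every $m$. For fixed $m$ this condition defines an admissible class, by (B2). So we may assume that $\cE$ is admissible.

In (a), the forward implication follows from \eqref{eq:bar}. For the converse, let $\cE^j$ be the class built from $\cE$ and the $j$-connective spectra. Certainly $\Ss\Phi\in\cE^0$. Suppose that $\Ss\Phi\in\cE^j$. As $\Sigma\Ss\Omega B$ is $2$-connective, the cofiber $C$ of $\Ss\Phi\to\fib(\Ss f)$ lies in $\Sigma^2\cE^j$. Hence $\Sigma^{-1}C\in\cE^{j+1}$, and so $\Ss\Phi\in\cE^{j+1}$. Finally, $\cE^j=\cE$ for large $j$.

In (b), the layers of the second tower in (B5) lie in $\cE$. So does the fiber of the map to a sufficiently high stage.
\end{proof}

For instance, the fiber sequences $\A^n\smallsetminus0\to BSL_{n-1}\to BSL_n$ and part (a) show that $BSL_n\in\cS$.

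\subsection{The estimates for a single step}

Write $\Delta(E)$ for the fiber of $E\to\omega\sigma E$. The next statement is a stable form of the theorem of \cite{ABH}.

\begin{prop}
\label{prop:stable}
Let $q\geq2$. If an $S^1$-spectrum $E$ is $c$-connective and $q$-effective, then $\Delta(E)$ is $(c+1)$-connective and $q$-effective. In particular, $\sigma$ is conservative on bounded below $2$-effective spectra.
\end{prop}

\begin{proof}
Effectivity follows from (B2). Let $X$ be a cell of type $(m,q)$ with $m\geq q+2$. By (B4), the fiber of $X\to\Omega_T\Sigma_TX$ is $(m+q-1)$-connective. By (B1), this map agrees with $\Ss X\to\Omega_T\Sigma_T\Ss X$ on homotopy sheaves in degrees at most $2m-2$. So the latter map has $(m+q-1)$-connective fiber too.

The functor $E\mapsto\fib(E\to\Omega_T\Sigma_TE)$ preserves colimits. By (B2), it therefore takes $c$-connective $q$-effective spectra to $(c+q-1)$-connective spectra. Applying this to $\Sigma_T^rE$, we see that $\Omega_T^r\Sigma_T^rE\to\Omega_T^{r+1}\Sigma_T^{r+1}E$ has $(c+q+r-1)$-connective fiber. The colimit over $r$ is $\omega\sigma E$, which proves the estimate.

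If $\sigma E=0$, then $E=\Delta(E)$. So $E$ is infinitely connective, and hence zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:adapted}]
Put $I=\fib(\one\to R)$. The fiber of $E\to\omega(R\wedge\sigma E)$ is an extension of $\omega(I\wedge\sigma E)$ by $\Delta(E)$. The first assertion is now immediate from Proposition \ref{prop:stable}.

Let $R=\HZ$, and let $E$ be $n$-small and $2$-effective. By (B6), $I$ is connective and $1$-effective, and $I[1/2]$ is $1$-connective. So the fiber is $(n+1)$-connective after inverting $2$.

For the condition on cells, apply $f_2$ to the cells from which $E$ is built. This shows that $E$ is built from spectra $E'$ that are $c$-connective and $q$-effective, with $c\geq0$, $q\geq2$ and $c+q\geq n$. Then $\Delta(E')$ is $(c+1)$-connective and $q$-effective, while $\omega(I\wedge\sigma E')$ is $c$-connective and $(q+1)$-effective. By (B2), both are built from cells of the required types.
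\end{proof}

\begin{prop}
\label{prop:step}
Let $\cJ$ be adapted to $R$, and let $P$ be simply connected with $\Ss P\in\Sigma^2\cJ_n$. Let $\Ss P\to E$ be a map with $2$-effective target and with cofiber in $\Sigma^4\cJ_n$. Put $E'=\omega(R\wedge\sigma E)$. Then $E'\in\Sigma^2\cJ_n$, and the fiber $\Phi$ of $P\to\Om E'$ is simply connected with $\Ss\Phi\in\Sigma^2\cJ_{n+1}$.
\end{prop}

\begin{proof}
We have $E\in\Sigma^2\cJ_n$. So $E\to E'$ has fiber in $\Sigma^2\cJ_{n+1}$, and $E'\in\Sigma^2\cJ_n$. The fiber of $\Ss P\to E$ lies in $\Sigma^3\cJ_n\subset\Sigma^2\cJ_{n+1}$. Hence the composite
\begin{align*}
  \Ss P\longrightarrow\Ss\Om E'\longrightarrow E'
\end{align*}
has fiber in $\Sigma^2\cJ_{n+1}$. By (B5), the second map has fiber in $\Sigma^4\cJ_n$. It follows that the first map has fiber in $\Sigma^2\cJ_{n+1}$. By Proposition \ref{prop:fibers}(a), $\Ss\Phi\in\Sigma^2\cJ_{n+1}$. Since $\Phi$ is connected with abelian $\pi_1$, it is simply connected by (B1).
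\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:adjoints}]
Let $f$ be a map in $\cS$ such that $\Sigma^\infty f$ is an equivalence. Then $\Ss f$ is an equivalence by Proposition \ref{prop:stable}. So the fiber of $f$ is trivial, by Proposition \ref{prop:fibers}(a) and (B1). The inclusion $\Omega^\infty\cD\subset\cS$ follows from (B2) and Proposition \ref{prop:fibers}(b).

Let $X_0\in\cS_r$, and define $X_{j+1}=\fib(X_j\to\Omega^\infty\Sigma^\infty X_j)$. By Propositions \ref{prop:fibers} and \ref{prop:step}, $X_j$ is $(2+r)$-effective and $(2+r+j)$-connective. So $A_j=\Omega^r_TX_j$ is $(2+j)$-connective. There are fiber sequences
\begin{align*}
  A_{j+1}\longrightarrow A_j\longrightarrow B_j=\Omega^\infty(T^{-r}\wedge\Sigma^\infty X_j),
\end{align*}
with $B_j\in\cS$. Apply Proposition \ref{prop:fibers}(a), first to $*\to B_j$ and then to $A_{j+1}\to A_j$. This shows that $\Ss A_{j+1}\to\Ss A_j$ has $2$-effective fiber. Hence $\Ss A_0/f_2\Ss A_0\simeq\Ss A_j/f_2\Ss A_j$ is $(2+j)$-connective for all $j$. So $A_0\in\cS$.
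\end{proof}

\subsection{Higher Blakers--Massey for a gauge}

Let $W$ be a finite set. For a $W$-cube $\cX$ and $V\subset W$, let $\partial_V\cX$ be the total fiber of the face with vertices $\cX_A$, $A\supset W\smallsetminus V$. For an object $E$, let $e_V(E)$ be the cube that is constant with value $E$ on the sets $A$ disjoint from $V$, and trivial elsewhere. Then $\partial_{V'}e_V(E)$ is $E$ if $V'=V$, and is trivial otherwise.

Every cube is the top of a finite tower whose fibers are the cubes $e_V(\partial_V\cX)$. To see this, list the subsets $V_1,V_2,\dots$ of $W$ in order of increasing size. Take as the $i$-th stage the right Kan extension of $\cX$ from the vertices $W\smallsetminus V_1,\dots,W\smallsetminus V_i$. On this stage, $\partial_V$ is $\partial_V\cX$ if $V\in\{V_1,\dots,V_i\}$, and is trivial otherwise.

\begin{thm}
\label{thm:BM}
Let $\cJ$ be a gauge and $\cX$ a $W$-cube in $\Spc_*$. Suppose that, for every $V\subset W$, the space $\partial_V\cX$ is simply connected and $\Ss\partial_V\cX\in\Sigma^2\cJ_{|V|}$. Then, for every $V$,
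\begin{align*}
  \err_V(\cX):=\cofib(\Ss\partial_V\cX\to\partial_V\Ss\cX)\ \in\ \Sigma^4\cJ_{|V|}.
\end{align*}
\end{thm}

\begin{proof}
Let $\cA$ be the class of $W$-cubes $\cE$ of $S^1$-spectra with $\partial_V\cE\in\cJ_{|V|}$ for all $V$. It is closed under colimits and extensions, and it contains every objectwise $2|W|$-connective cube. It is also closed under objectwise smash products. This follows from the tower above and the formula
\begin{align*}
  e_V(E)\wedge e_{V'}(E')\simeq e_{V\cup V'}(E\wedge E').
\end{align*}

We prove the theorem for each stage of the tower of $\cX$, by induction, starting with the trivial cube. All stages are objectwise simply connected, because all fibers are. Let $\cB'\to\cB$ be one step, with fiber $\cF=e_{V_i}(\partial_{V_i}\cX)$. Then $\Ss\cF\in\Sigma^2\cA$, and $\Ss\cB\in\Sigma^2\cA$ by the induction hypothesis.

The layers $(\Sigma^{-1}\Ss\cB)^{\wedge j}$ of the first tower in (B5) lie in $\Sigma\cA$. So does the fiber of the map from $\Ss\Omega\cB$ to a sufficiently high stage. Hence $\Sigma\Ss\Omega\cB\in\Sigma^2\cA$. By \eqref{eq:bar}, the cofiber $\mathcal{C}$ of $\Ss\cF\to\fib(\Ss\cB'\to\Ss\cB)$ lies in $\Sigma^4\cA$.

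For each $V$, the sequence $\Ss\partial_V\cF\to\Ss\partial_V\cB'\to\Ss\partial_V\cB$ is a fiber sequence, since one outer term vanishes and the remaining map is an equivalence. Also $\Ss\partial_V\cF\simeq\partial_V\Ss\cF$. We obtain a fiber sequence
\begin{align*}
  \partial_V\mathcal{C}\longrightarrow\err_V(\cB')\longrightarrow\err_V(\cB),
\end{align*}
whose outer terms lie in $\Sigma^4\cJ_{|V|}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:higher}]
Let $\cX'$ be an $m$-dimensional face of $\cX$. Put $P=\tfib\cX'$ and $E=\tfib\Ss\cX'$. The spectrum $E$ is $2$-effective, since the vertices of $\Ss\cX'$ are. By Theorem \ref{thm:BM}, the map $\Ss P\to E$ has cofiber in $\Sigma^4\cJ_m$.

With the notation of Proposition \ref{prop:step}, the total fiber of $GF\cX'$ is $\Om E'$. The total fiber of $\cX'\to GF\cX'$ is $\Phi$. Both satisfy the required estimates, by Propositions \ref{prop:step} and \ref{prop:fibers}(b). Every face of $\cX\to GF\cX$ is of one of these two forms, or is a face of $\cX$.
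\end{proof}

\subsection{Estimates for the cobar construction}

A cosimplicial pointed space $Z$ defines a diagram $A\mapsto Z_A=Z^{|A|-1}$ on the nonempty subsets of $[n]=\{0,\dots,n\}$. The limit of this diagram is $\Tot_nZ$. For $\emptyset\neq A_0\subset A_1\subset[n]$, let $Z(A_0,A_1)$ be the total fiber of the face between $A_0$ and $A_1$. The fiber of $\Tot_nZ\to\Tot_{n-1}Z$ is $Z(\{n\},[n])$.

The following is a variant of the uniformity of faces used in \cite{CH,BH}.

\begin{prop}
\label{prop:faces}
Up to equivalence, $Z(A_0,A_1)$ depends only on $|A_0|$ and $|A_1|$.
\end{prop}

\begin{proof}
Let $a$ and $b$ be adjacent in $A_1$, with $a\in A_0$ and $b\notin A_0$. It suffices to show that we may replace $a$ by $b$ in $A_0$. Let $C$ range over the sets with $A_0\smallsetminus\{a\}\subset C\subset A_1\smallsetminus\{a,b\}$. The inclusions of $C\cup\{a\}$ and $C\cup\{b\}$ in $C\cup\{a,b\}$ have a common order-preserving retraction, which identifies $a$ with $b$. It is natural in $C$.

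Apply $Z$ and take total fibers over $C$. We obtain two maps $i_a$ and $i_b$ with a common retraction $\rho$. So $\fib(i_a)\simeq\Omega\fib(\rho)\simeq\fib(i_b)$, and these are the two total fibers in question.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tower}]
Put $Z=\fC(Y)$. On the subsets of $[n]$ that contain $n$, the diagram $A\mapsto Z_A$ does not involve the coaction of $Y$. It is the $n$-cube obtained from the $0$-cube $GY$ by applying $\cX\mapsto(\cX\to GF\cX)$ a total of $n$ times. By Theorem \ref{thm:higher} it is uniform.

The total fibers of its faces are iterated fibers of maps between simply connected spaces. So they are $2$-effective, by Proposition \ref{prop:fibers}(a). By Proposition \ref{prop:faces}, every $Z(A_0,A_1)$ is equivalent to one of these total fibers. Hence
\begin{align*}
  Z(A_0,A_1)\in\cS,\qquad \Ss Z(A_0,A_1)\in\Sigma^2\cJ_{|A_1\smallsetminus A_0|}.
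\end{align*}
Take $\Phi_n=Z(\{n\},[n])$ and use Proposition \ref{prop:fibers}(a). By induction on $n$, this proves that $P_n\in\cS$ and that (a) holds.

For (b), extend $A\mapsto Z_A$ to a cartesian $[n]$-cube $\cX$ with initial vertex $P_n$. Then $\partial_{[n]}\cX$ is trivial, and $\partial_V\cX=Z([n]\smallsetminus V,[n])$ for $V\neq[n]$. By Theorem \ref{thm:BM}, $\tfib\Ss\cX$ lies in $\Sigma^4\cJ_{n+1}$. This total fiber is the fiber of $\Ss P_n\to\Tot_n\Ss Z$.
\end{proof}

\section{Limits of small spectra}
\label{sec:small}

In this section $\cd_2(k)<\infty$, and we prove Theorem \ref{thm:limits}. For $E\in\SH(k)$, write $\pi_i(E)_j$ for the sheaf $\pi_i\,\omega(E\wedge\Gm^{\wedge j})$. For a finitely generated extension $L/k$, put
\begin{align*}
  \delta(L)=\cd_2(k)+\trdeg(L/k)\ \geq\ \cd_2(L).
\end{align*}

\begin{prop}
\label{prop:vanishing}
If $N\in\SH(k)$ is $n$-small, then $\pi_i(N)_j(L)=0$ whenever $n>i$ and $n>\delta(L)+i-j+1$.
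\end{prop}

\begin{proof}
Let $\cV$ be the class of $E\in\SH(k)$ such that $\pi_i(E)_j(L)=0$ whenever $j-i>\delta(L)$. It is closed under colimits, extensions and smashing with $\Gm$.

We claim that $\cV$ is closed under smashing with $U_+$, for $U$ smooth. First let $U$ be projective. By Atiyah duality, the sections of $E\wedge U_+$ over $L$ are the $E$-cohomology of $U_L$, twisted by the Thom space of the tangent bundle. The coniveau spectral sequence therefore computes $\pi_i(E\wedge U_+)_j(L)$ from the groups
\begin{align*}
  \pi_{i-a}(E)_{j+a}(L(x)),\qquad x\in U_L,\quad a=\trdeg(L(x)/L).
\end{align*}
These vanish when $j-i>\delta(L)$, because $\delta(L(x))=\delta(L)+a$.

In general we may assume that $U$ is affine, and we induct on its dimension. Embed $U$ densely in a smooth projective $\bar U$. Stratify the complement by smooth affine schemes $Z$ with trivial normal bundles, of ranks $c\geq1$. By purity, $\Sigma^\infty U_+$ is an iterated extension of $\Sigma^\infty\bar U_+$ and of the cells $S^{c-1}\wedge\Gm^{\wedge c}\wedge Z_+$. The claim follows. Consequently $\cV$ is closed under smashing with any effective connective spectrum.

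Next we show that $\one/2\in\cV$. By the Milnor conjectures \cite{Vo03,OVV}, we have $H^p(L,\ZZ/2(j))=0$ and $I^p(L)=0$ for $p>\delta(L)$. Here $I^p(L)$ is the $p$-th power of the fundamental ideal of the Witt ring. So $\HZ/2\in\cV$, and by (B6) also $\HZt/2\in\cV$.

Put $J=\fib(\one\to\HZt)$, which is effective and $1$-connective. For every $m$, the spectrum $\one/2$ is an iterated extension of the $m$-connective spectrum $J^{\wedge m}/2$ and of the spectra $J^{\wedge l}\wedge\HZt/2\in\cV$, for $l<m$. Taking $m>i$ shows that $\one/2\in\cV$.

It follows that $\pi_i(C/2)_j(L)=0$ for every cell $C$ of type $(c,q)$ with $c+q+j-i>\delta(L)$. Hence $\pi_i(N/2)_j(L)=0$ for $n+j-i>\delta(L)$. Under the hypotheses of the proposition, $\pi_{i+1}(N/2)_j(L)$ therefore vanishes, so $\pi_i(N)_j(L)$ has no $2$-torsion. It then embeds in $\pi_i(N[1/2])_j(L)$, which is zero since $i<n$.
\end{proof}

\begin{prop}
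\label{prop:dimension}
Given $i$, $j$ and $d$, the following holds for all sufficiently large $n$. If $N$ is the limit of a tower of $n$-small spectra, then $\pi_i(N)_j$ vanishes on all smooth schemes of dimension at most $d$.
\end{prop}

\begin{proof}
Let $\dim U\leq d$ and let $N'$ be $n$-small. Homotopy sheaves inject into their generic stalks. So by Proposition \ref{prop:vanishing}, for large $n$ the sheaves $\pi_l(N')_j$ with $i\leq l\leq i+d+1$ vanish on the small Nisnevich site of $U$. That site has cohomological dimension at most $d$. Hence the spectrum of sections of $N'\wedge\Gm^{\wedge j}$ over $U$ has no homotopy in degrees $i$ and $i+1$. The Milnor sequence completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limits}]
Part (a) follows from Proposition \ref{prop:dimension}, since we may discard any finite number of terms of the tower.

For (c), let $\Phi$ be the fiber of a map $E\to E'$ in $\cD$, and suppose that $\Phi$ is $n$-small. Then $\omega\Phi$ is $1$-connective and $n$-small. By Proposition \ref{prop:fibers}, first $\Ss\Omega^\infty\Phi$ and then the fiber of $\Ss\Omega^\infty E\to\Ss\Omega^\infty E'$ are $n$-small. Now apply $\sigma$.

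For (b), we first express the relevant conditions in terms of slices. A spectrum $N$ is $q$-effective if and only if its slices below $q$ vanish. It is $n$-small if and only if
\begin{itemize}
\item $N$ is connective and $N[1/2]$ is $n$-connective;
\item $s_qN=0$ for $q<0$, and $s_qN$ is $(n-q)$-connective for $0\leq q<n$.
\end{itemize}
These conditions are necessary because $s_q$ preserves connectivity and kills cells of weight greater than $q$. They are sufficient by (B2), applied to $s_0N,\dots,s_{n-1}N$ and $f_nN$. By (B1) and (B2), being $n$-small and lying in $\cD$ are therefore conditions on the individual groups
\begin{align}
\label{eq:groups}
  \pi_i(N)_j(L)\qquad\text{and}\qquad\pi_i(s_qN)_{-q}(L).
\end{align}
Each such group is required to vanish, to be $2$-primary torsion, or is unconstrained.

Put $\Phi_t=\fib(E\to E_t)$. It is the limit of the $(t+1)$-small spectra $\fib(E_u\to E_t)$, $u\geq t$. We claim that each of the groups \eqref{eq:groups} vanishes for $N=\Phi_t$ once $t$ is large.

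For the first kind of group this is Proposition \ref{prop:dimension}. It follows that $E$ is $2$-connective, and hence that every $\Phi_t$ is connective. For the second kind, (B3) gives
\begin{align*}
  \pi_i(s_q\Phi_t)_{-q}(L)\cong\pi_i\bigl|\,\omega(\Gm^{-q}\wedge\Phi_t)(\hat\Delta^\bullet_L)\,\bigr|.
\end{align*}
All terms of this simplicial spectrum are connective. For large $t$, the terms of simplicial degree at most $i$ have no homotopy in degrees at most $i$, by Proposition \ref{prop:dimension} and (B3). So $\pi_i$ of the realization vanishes, which proves the claim.

Thus each group \eqref{eq:groups} for $E$ agrees with the corresponding group for $E_t$ when $t$ is large. So $E\in\cD$. In the same way, each group for $\fib(E\to E_n)$ agrees with the corresponding group for the $(n+1)$-small spectrum $\fib(E_t\to E_n)$ when $t$ is large. So $\fib(E\to E_n)$ is $(n+1)$-small.
\end{proof}

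\section{The rational Lie model}
\label{sec:rational}

In this section $k$ is not formally real. We identify rational $S^1$-spectra with $\A^1$-invariant complexes of Nisnevich sheaves of $\QQ$-vector spaces. The point is that in weight at least two these complexes acquire transfers automatically.

\begin{prop}
\label{prop:rational}
The functor $\omega$ exhibits $\DM^\eff(k,\QQ)$ as a symmetric monoidal localization of $\SH^{S^1}(k)_\QQ$, with left adjoint $\sigma$. Every bounded below, $2$-effective, rational $S^1$-spectrum is local.
\end{prop}

\begin{proof}
By Morel's theorem, $\SH(k)_\QQ\simeq\DM(k,\QQ)$ \cite[16.2]{CD}. By cancellation \cite{Vo10}, $\DM^\eff(k,\QQ)$ is a full subcategory of it. Ayoub \cite[Th\'eor\`eme B.1]{Ay} proved that forgetting transfers identifies $\DM^\eff(k,\QQ)$ with the category of $\A^1$-invariant complexes of \'etale sheaves of $\QQ$-vector spaces. This gives the first assertion.

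Let $E$ be as in the second assertion. The first assertion shows that $\sigma\Delta(E)=0$. Since $\Delta(E)$ is bounded below and $2$-effective, it vanishes by Proposition \ref{prop:stable}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lie}]
Quillen \cite{Qu} gave an equivalence between simply connected rational spaces and differential graded Lie algebras with homology in degrees at least one. It naturally identifies $\pi_{i+1}$ with $H_i$, and reduced rational chains with reduced Chevalley--Eilenberg chains. Apply it objectwise to presheaves on smooth $k$-schemes.

On each side, invert the maps that induce isomorphisms on Nisnevich homotopy or homology sheaves. On the one side we obtain the pointed simply connected Nisnevich sheaves with rational homotopy sheaves. On the other we obtain the Lie algebras in $1$-connective complexes of Nisnevich sheaves. In both cases the localization functor is sheafification, and its fully faithful right adjoint is the objectwise connective cover.

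By (B1), $\A^1$-invariance on either side means that the homotopy or homology sheaves are strictly $\A^1$-invariant. Recall that algebras in a symmetric monoidal localization are the algebras whose underlying object is local \cite[2.2.1]{HA}. Thus pointed simply connected rational motivic spaces $X$ correspond to $1$-connective Lie algebras $L$ in $\SH^{S^1}(k)_\QQ$.

Under this correspondence $\Ss X$ is the reduced Chevalley--Eilenberg complex of $L$. So it has an exhaustive filtration with quotients $\Sym^j(\Sigma L)$, $j\geq1$. If $L$ is $2$-effective, then so is $X$.

Conversely, suppose that $X$ is $2$-effective and that $\Sigma L/f_2\Sigma L$ is $m$-connective. For $j\geq2$, the quotient of $\Sym^j(\Sigma L)$ by its $2$-effective cover is then $(m+2)$-connective, because $\Sigma L$ is $2$-connective. Since $\Ss X/f_2\Ss X=0$, it follows that $\Sigma L/f_2\Sigma L$ is $(m+1)$-connective. By induction it vanishes.

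Hence $\cS_\QQ$ corresponds to the $1$-connective $2$-effective Lie algebras in $\SH^{S^1}(k)_\QQ$. By Proposition \ref{prop:rational} and (B2), these are precisely the $1$-connective $2$-effective Lie algebras in $\DM^\eff(k,\QQ)$. The formula for $\tilde M(X)$ holds because $\sigma$ is symmetric monoidal and preserves colimits.
\end{proof}

\begin{rem}
Every $X\in\cS$ has a rationalization, with homotopy sheaves $\pi_i(X)\otimes\QQ$ \cite{AFH} and $S^1$-suspension spectrum $\Ss X\otimes\QQ$. It therefore lies in $\cS_\QQ$. So the rational unstable homotopy sheaves of $X$ are the homology sheaves of a Lie algebra in motives, and in particular they have transfers.
\end{rem}

\section{Background on motivic spaces and spectra}
\label{sec:background}

Here are the results that we have quoted.

\subsection*{(B1) Connectivity}
The following facts are due to Morel \cite{Mo05,Mo12}; see also \cite{AWW}. Motivic localization preserves connectivity of spaces and of $S^1$-spectra, and $\Omega_{\Gm}$ preserves connectivity. A simply connected Nisnevich sheaf, or a sheaf of spectra, is $\A^1$-invariant if and only if its homotopy sheaves are strictly $\A^1$-invariant. Such sheaves inject into their generic stalks.

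The homotopy $t$-structures are nondegenerate, and a tower whose terms are increasingly connective has trivial limit. A connected motivic space $X$ with abelian $\pi_1$ is $c$-connective if and only if $\Ss X$ is. If $X$ is $c$-connective with $c\geq2$, then $X\to\Om\Ss X$ has $(2c-1)$-connective fiber.

\subsection*{(B2) Effectivity}
Write $f_q$ for the $q$-effective cover and $s_q=f_q/f_{q+1}$. These functors preserve colimits and connectivity. A spectrum is $c$-connective and $q$-effective if and only if it is built from cells of type $(c,q)$. An effective $\PP^1$-spectrum $E$ is $c$-connective if and only if $\omega E$ is. See \cite[Proposition 4]{Ba17} and \cite[Section 6]{BY}.

The functors $\sigma$ and $\omega$ preserve colimits, connectivity, and $q$-effectivity for $q\geq0$. For $\omega$, the last property is a theorem of Levine \cite[Theorems 7.1.1 and 9.0.3]{Le08}.

\subsection*{(B3) The zeroth slice}
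Let $L/k$ be a finitely generated field extension, and let $\hat\Delta^m_L$ be the semilocalization of the algebraic simplex $\Delta^m_L$ at its vertices. For $E\in\SH(k)$ we have
\begin{align*}
  (\omega s_0E)(L)\simeq|(\omega E)(\hat\Delta^\bullet_L)|.
\end{align*}
This is due to Levine \cite{Le08}; see also \cite{MW}. The homotopy groups of $(\omega E)(\hat\Delta^m_L)$ inject into those of $\omega E$ at the generic point \cite{CTHK}.

\subsection*{(B4) The $\PP^1$-Freudenthal theorem}
Let $X\in O(S^{p,q})$ with $p-q\geq2$ and $q\geq2$. Asok, Bachmann and Hopkins \cite[Theorem 1]{ABH} prove that the fiber of $X\to\Omega_T\Sigma_TX$ lies in $O(S^{a,2q})$, where $a=\min(2p-1,p+2q-1)$. We use only the following consequence. If $X$ is a cell of type $(m,q)$ with $m\geq q\geq2$, then this fiber is $(m+q-1)$-connective.

\subsection*{(B5) Two towers}
Let $B$ be a simply connected motivic space. Then $\Ss\Omega B$ maps to a natural tower with layers $(\Sigma^{-1}\Ss B)^{\wedge j}$, $j\geq1$. Let $E$ be a $1$-connective $S^1$-spectrum. Then $\Ss\Om E$ maps to a natural tower with layers $(E^{\wedge j})_{h\Sigma_j}$, $j\geq1$, and the map to the first stage is the counit. In both cases the map to the $n$-th stage has $(n+1)$-connective fiber.

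For ordinary spaces and spectra these are the Goodwillie--Arone towers \cite{Ar,AK}. They are natural and commute with filtered colimits, so they exist for Nisnevich sheaves, with the same estimates on stalks. The motivic statements follow by $\A^1$-localization and (B1).

\subsection*{(B6) Motivic cohomology}
The fiber $I$ of $\one\to\HZ$ is $f_1\one$ \cite{Vo04}, so it is connective and $1$-effective. By Morel's computation of $\pi_0(\one)$, the sheaf $\pi_0(I)_0$ is the fundamental ideal of $GW$. If $k$ is not formally real, this sheaf is $2$-primary torsion. Then $I[1/2]$ is $1$-connective by (B2), and $I$ is $1$-small.

The spectrum $\HZt$ is the zeroth truncation of $\one$ among effective spectra. So the fiber of $\one\to\HZt$ is effective and $1$-connective. The fiber $J'$ of $\HZt\to\HZ$ has homotopy sheaves only in degree zero, where $\pi_0(J')_j(L)=I^{j+1}(L)$ \cite[Theorem 17]{Ba17}.

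\end{document}
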